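\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\Wh}{\mathrm{Wh}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Branched covers in a given homotopy class]{Branched covers in a given homotopy class and BLD-maps from generalized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57M12; Secondary 30C65, 30L10}
\keywords{branched covers, Berstein--Edmonds theorem, BLD-maps, decomposition spaces, Semmes metrics}

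\begin{abstract}
We prove that a $\pi_1$-surjective map of degree at least $n$ between compact oriented PL $n$-manifolds, $n\ge4$, which is a branched cover on the boundary, is homotopic relative to the boundary to a branched cover. The bound $n$ is optimal for every closed target. This gives the theorems of Edmonds and of Berstein and Edmonds in all dimensions, and determines which Semmes spaces admit BLD-maps of finite degree onto $\bS^n$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns branched covering maps with prescribed boundary values and prescribed homotopy class, and geometrically controlled branched covers from decomposition spaces $\bS^n/G$ onto $\bS^n$.

The three-dimensional picture shows how the two subjects are related. Collapsing the Whitehead continuum to a point gives a space $\bS^3/\Wh$ which is not a manifold, but which carries the self-similar metrics of Semmes \cite{Se}. Heinonen and Rickman \cite{HR} showed that it still admits a BLD-map onto $\bS^3$, that is, a discrete and open map which changes lengths of paths by at most a fixed factor. Pankka, Rajala, and Wu \cite{PRW} obtained such maps in every degree $d\ge3$ by repeating at all scales a single branched cover of the region between two consecutive solid tori. The copies must fit together, so this cover has prescribed boundary values, and no sheets may be added. The extension theorem of Berstein and Edmonds \cite{BE2} supplies it.

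By a \emph{branched cover} $f\colon X\to N$ between compact oriented PL $n$-manifolds we mean a PL map with $f^{-1}(\partial N)=\partial X$ which, when made simplicial, maps every $n$-simplex onto an $n$-simplex and preserves its orientation. Such maps are discrete, open, and BLD. In an arbitrary dimension $n$, the construction above raises three questions.
\begin{enumerate}
\item When does a branched cover from $\partial W$ to the boundary of a punctured sphere extend over $W$?\label{q1}
\item Which maps between $n$-manifolds are homotopic to branched covers?\label{q2}
\item Which Semmes spaces $\bS^n/G$ admit BLD-maps onto $\bS^n$?\label{q3}
\end{enumerate}

For $n=3$, question \eqref{q1} is answered for all degrees $d\ge3$ in \cite[Theorem 6.2]{BE2} and \cite[Theorem 3.1]{PRW}. Concerning \eqref{q2}, Edmonds \cite{Ed} proved that \emph{a $\pi_1$-surjective map of degree at least $3$ between closed oriented $3$-manifolds is homotopic to a branched cover}. For $n=4$, Piergallini and Zuddas have treated ribbon fillable boundary covers \cite{PZ1} and particular targets \cite{PZ2}. In all dimensions, Alexander \cite{Al} constructed branched covers of $\bS^n$ whose degree depends on a triangulation, and Pankka and Wu \cite{PW} proved extension theorems for particular boundary maps of large degree.

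Our main result answers \eqref{q1} and \eqref{q2} together.

\begin{theorem}\label{thm:main}
Let $M$ and $N$ be compact, connected, oriented PL $n$-manifolds, $n\ge4$, possibly without boundary. Let $g\colon(M,\partial M)\to(N,\partial N)$ be a continuous map of degree $d\ge n$ which is surjective on fundamental groups and restricts to a branched cover $\partial M\to\partial N$. Then $g$ is homotopic, relative to $\partial M$, to a branched cover.
\end{theorem}

The bound does not depend on the manifolds or on the boundary cover. If $g_*\pi_1(M)$ has index $k$, we may lift $g$ to a $k$-fold covering space of $N$, so the conclusion holds whenever $d\ge kn$. There is no closed target for which the bound can be lowered.

\begin{theorem}\label{thm:sharp}
Let $N$ be a closed, connected, oriented PL $n$-manifold, $n\ge4$, and let $1\le d<n$. Then some $\pi_1$-surjective map of degree $d$ from a closed manifold to $N$ is not homotopic to a branched cover.
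\end{theorem}

For $N=\bS^n$, Theorem \ref{thm:sharp} is due to Berstein and Edmonds \cite{BE1}. For the same target, Theorem \ref{thm:main} contains the statement that every closed, connected, oriented PL $n$-manifold is an $n$-fold branched cover of $\bS^n$; see \cite{Hi,Hir,Mo} for $n=3$, \cite{Pi} for $n=4$, and \cite{HKM} for the question in higher dimensions. Taking punctured spheres as targets, we obtain the Berstein--Edmonds theorem with arbitrary boundary data.

\begin{theorem}\label{thm:ext}
Let $W$ be a compact, connected, oriented PL $n$-manifold, $n\ge4$, and let $W'$ be $\bS^n$ with the interiors of $p\ge1$ disjoint PL balls removed. Suppose that $\phi\colon\partial W\to\partial W'$ is a branched cover which has the same degree $d\ge n$ over each component of $\partial W'$. Then $\phi$ extends to a branched cover $W\to W'$.
\end{theorem}

With one more sheet, existence is accompanied by uniqueness. Branched covers $f_0,f_1\colon M\to N$ of closed manifolds are \emph{concordant} if they are the boundary values of a branched cover $M\times[0,1]\to N\times[0,1]$.

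\begin{corollary}\label{cor:conc}
Let $M$ and $N$ be closed, connected, oriented PL $n$-manifolds, $n\ge3$, and let $d\ge n+1$. Then concordance classes of $\pi_1$-surjective branched covers $M\to N$ of degree $d$ correspond bijectively to homotopy classes of $\pi_1$-surjective maps of degree $d$.
\end{corollary}

Finally, we answer \eqref{q3}. The definitions are in Section \ref{sec:Semmes}; the degree of a BLD-map is its maximal multiplicity.

\begin{theorem}\label{thm:BLD}
Let $n\ge3$ and $d\ge n$. Let $\bS^n/G$ be the decomposition space of an initial package with $m$ pieces, and let $d_\lambda$ be a Semmes metric with scaling constant $\lambda\in(0,1)$. Then there is a BLD-map $(\bS^n/G,d_\lambda)\to\bS^n$ of degree $d$ if and only if $m\lambda^n<1$.
\end{theorem}

For $n=3$ and small $\lambda$, the existence is \cite[Theorem 4.1]{PRW}.

The proofs rest on one operation, which reverses the classical addition of a sheet along a slit. We cut a fundamental domain out of a branched cover and sew up the cut. This lowers the degree by one, and it does not change the manifold if the domain is a ball. The domain is assembled from local sections over dual cells, and neighboring cells must use different sheets. Since $n+1$ cells meet at a vertex, the process can be continued down to degree $n$, provided that at most $j$ sheets branch along each stratum of codimension $j$. We arrange this last condition by applying the same operation in the links of the strata.

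We make no claim that the branch sets are submanifolds, and we do not address the questions in \cite{PRW} on maps from $\R^3$ into the Whitehead manifold and the Whitehead space.

Sheets are removed in Section \ref{sec:removal}, and branching is made generic in Section \ref{sec:generic}. Section \ref{sec:extension} treats the case where the target is a ball. Theorem \ref{thm:main} and its topological consequences are proved in Section \ref{sec:deformation}, and Theorem \ref{thm:BLD} in Section \ref{sec:Semmes}.

\section{Fundamental domains and removal of sheets}
\label{sec:removal}

From now on manifolds are compact, oriented, and PL unless stated otherwise, and balls, collars, and homeomorphisms are PL. We use regular neighborhoods, general position, and handle theory as in \cite{RS}. In particular, removing an $n$-ball from the interior of another leaves an annulus $\bS^{n-1}\times[0,1]$, and replacing a ball in a manifold by another ball does not change the manifold.

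Let $f\colon X\to N$ be a branched cover of degree $d$ onto a connected $n$-manifold; $X$ may be disconnected. A \emph{triangulation of $f$} is a pair of triangulations in which $f$ is simplicial. Subdivisions of $N$ lift to subdivisions of $X$. A \emph{lift} of a simplex of $N$ is a simplex of $X$ mapped onto it.

The local index at $x$ is the number of preimages near $x$ of a regular value near $f(x)$. The indices in each fiber add up to $d$. The points of index greater than one form the branch set $B_f$, a subcomplex of dimension at most $n-2$. The star of a simplex not contained in $B_f$ is mapped isomorphically onto the star of its image. The number of sheets which branch over $y$ is
\[
a_f(y)=d-\#\bigl(f^{-1}(y)\setminus B_f\bigr).
\]
This function is constant on open simplices and additive over the components of $X$. If we alter $f$ only over the interior of a ball $U$, then $a_f$ does not change on $\interior N\setminus\interior U$, because the indices there can be computed with regular values outside $U$.

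We call $f$ \emph{generic} if
\[
\dim\{y\in\interior N: a_f(y)\ge j\}\le n-j\qquad\text{for all }j\ge1,
\]
where a set of negative dimension is empty. Equivalently, $a_f\le n-\dim\tau$ on each open simplex $\tau$ in $\interior N$.

\subsection{Removing a sheet}

A \emph{fundamental domain} for $f$ is a compact $n$-dimensional submanifold $A\subset X$ with the following properties:
\begin{itemize}
\item[(i)] the frontier $\Sigma$ of $A$ in $X$ is a closed $(n-1)$-manifold in $\interior X$;
\item[(ii)] $f(A)=N$, and no point of $A\setminus\Sigma$ has the same image as another point of $A$.
\end{itemize}
We write $\mu_A(y)=\#(A\cap f^{-1}(y))$.

Fix a bicollar $c\colon\Sigma\times[-1,1]\to\interior X$ of $\Sigma$ with $c(\Sigma\times[0,1])\subset A$, and set
\[
A_-=A\setminus c(\Sigma\times[0,1)),\qquad A_+=A\cup c(\Sigma\times[-1,0]).
\]
By (ii), $f$ embeds a neighborhood of $A_-$, and
\[
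P=\overline{N\setminus f(A_-)}=f(c(\Sigma\times[0,1]))
\]
is a submanifold of $\interior N$ with boundary $f(c(\Sigma\times\{1\}))$. Let
\[
X_A=\overline{X\setminus A_+}\,\cup\,P,
\]
where $c(z,-1)$ is glued to $f(c(z,1))$. Define $f_A\colon X_A\to N$ by $f_A=f$ on the first piece and by
\[
f_A\bigl(f(c(z,t))\bigr)=f(c(z,-t)),\qquad z\in\Sigma,\ 0\le t\le1,
\]
on $P$.

\begin{lemma}\label{lem:removal}
The map $f_A$ is a branched cover of degree $d-1$. It coincides with $f$ on an open subset of $X_A$ identified with $X\setminus A$, and it maps the complement of this set bijectively onto $f(\Sigma)$. Moreover,
\begin{equation}\label{eq:a}
a_{f_A}\le a_f+\mu_A-1.
\end{equation}
\end{lemma}

\begin{proof}
By (ii), a point of $P$ has more than one representation $f(c(z,t))$ only if $t=0$, and then the formula fixes the point. So $f_A$ is well defined. It is PL, since its graph over $P$ is a PL image of $\Sigma\times[0,1]$.

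Matching $f(c(z,t))$ with $c(z,-t)$ for $t>0$ identifies $X_A\setminus f(\Sigma)$ with $X\setminus A$, and $f_A$ with $f$. The orientation induced on $P\setminus f(\Sigma)$ is everywhere opposite to that of $N$, so it extends to an orientation of $X_A$. Hence $f_A$ is a branched cover. A point outside $f(\Sigma)$ has exactly one preimage in $A$, so the degree is $d-1$. Finally, $y$ has at least $d-a_f(y)-\mu_A(y)$ unbranched preimages outside $A$, which gives \eqref{eq:a}.
\end{proof}

\subsection{Finding a fundamental domain}

A coloring of the vertices of a complex is \emph{proper} if no edge has two ends of the same color. The next lemma and its proof are taken from the work of Izmestiev, Klee, and Novik on balanced complexes \cite{IKN}.

\begin{lemma}\label{lem:color}
Let $\sigma$ be a $k$-simplex and $q\ge k$. A subdivision of $\partial\sigma$ which is properly colored by $\{0,\dots,q\}$ extends to a subdivision of $\sigma$ which is properly colored by the same set.
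\end{lemma}

\begin{proof}
Cone the boundary from a new vertex of color $0$. Now every monochromatic edge has color $0$. Call a simplex $F$ \emph{dull} if all its colors are less than $\dim F$. A dull simplex contains a monochromatic edge, so it is not contained in $\partial\sigma$.

Let $F$ be dull and maximal under inclusion, and let $r=\dim F$. By maximality, all colors in the link of $F$ exceed $r$. Star $F$ at a new vertex $w$ of color $r$. This creates no monochromatic edge. A new simplex has the form $w*F'*E$, where $F'$ is a proper face of $F$ and $E$ is in the link, both possibly empty. Its dimension is at most $\dim(F*E)$. If it were dull, then $E$ would be nonempty because of the color of $w$, and $F*E$ would be dull, contrary to maximality.

Thus the number of dull simplices decreases. When none is left, there is no monochromatic edge of color $0$, and the coloring is proper.
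\end{proof}

\begin{proposition}\label{prop:domain}
Let $n\ge3$ and let $f\colon X\to N$ be a generic branched cover. Let $O$ and $R$ be disjoint compact polyhedra in $X$ such that $B_f\subset R$, $f|O$ is injective, $\partial N\subset f(O)$, and
\begin{equation}\label{eq:enough}
\#\bigl(f^{-1}(y)\setminus R\bigr)\ge n+1-a_f(y)\qquad\text{for }y\in N\setminus f(O).
\end{equation}
\begin{itemize}
\item[(a)] There is a fundamental domain $A\subset X\setminus R$ which is a regular neighborhood of the union of $O$ and a finite set, and for which
\begin{equation}\label{eq:good}
\dim\{y\in\interior N: a_f(y)+\mu_A(y)-1\ge j\}\le n-j\qquad\text{for all }j\ge0.
\end{equation}
In particular, $f_A$ is generic.
\item[(b)] Suppose also that $X$ is connected, $R=B_f$, and $O$ is a point or a component of $\partial X$. Then $A$ may be chosen to be a regular neighborhood of $O$.
\end{itemize}
\end{proposition}

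\begin{proof}
A \emph{marking} is a triangulation of $f$, with $O$ and $R$ as subcomplexes, together with a set of \emph{marked} vertices of $X$. We require that this set misses $R$, contains the vertices of $O$, and contains exactly one vertex over each vertex of $N$. Let $\Gamma$ be the full subcomplex spanned by the marked vertices.

\smallskip
\emph{Step 1: a marking gives a fundamental domain.} Let $D(x)$ be the star of a vertex $x$ in the barycentric subdivision, and let $A$ be the union of the cells $D(x)$ over the marked vertices. This is a regular neighborhood of $\Gamma$, disjoint from $R$. The set $A\cap\partial X=O\cap\partial X$ is an unbranched section over $\partial N$, hence a union of components of $\partial X$. So (i) holds.

For marked $x$, the map $D(x)\to D(f(x))$ is a homeomorphism. Hence $f(A)=N$, and $\mu_A=1$ on a dense open set. Since $f$ is open and $A$ is the closure of its interior, (ii) follows.

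Let $y\in\interior N$ lie in the open simplex of the barycentric subdivision given by a flag $\tau_0<\dots<\tau_k$. Then $y\in D(v)$ only for the vertices $v$ of $\tau_0$, and $y$ is interior to $\tau_k$. Therefore
\[
a_f(y)+\mu_A(y)-1\le(n-\dim\tau_k)+\dim\tau_0\le n-k.
\]
This proves \eqref{eq:good}, and $f_A$ is generic by \eqref{eq:a}.

\smallskip
\emph{Step 2: proof of} (a). We need a marking in which $\Gamma$ consists of $O$ and isolated vertices. Triangulate $f$ so that $O$ and $R$ are subcomplexes and $Z=f(O)$ is full, and then pass to the barycentric subdivisions. Let $J$ be the subcomplex of simplices disjoint from $Z$. Each simplex of $N$ is the join of a simplex of $Z$ and a simplex of $J$, one of which may be empty.

Call a simplex over $J$ \emph{free} if it is not contained in $R$ and does not span a simplex together with a vertex of $O$. A simplex over $J$ which has a free face is free. We claim that each $k$-simplex $\sigma$ of $J$ has at least $k+1$ free lifts.

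Let $\sigma$ be given by the flag $\tau_0<\dots<\tau_k$. Its lifts correspond to those of $\tau_k$. By \eqref{eq:enough} and genericity, at least $\dim\tau_k+1$ of them are not in $R$. If $\tau_0$ misses $Z$, all of these are free, and the claim follows. Otherwise $\dim\tau_0\ge1$, so $\dim\tau_k\ge k+1$. In this case $\tau_k\cap Z$ is a single face, and $f$ is unbranched along $O$. Hence only one lift of $\tau_k$ meets $O$, and we lose at most one lift of $\sigma$. This proves the claim.

We now subdivide $J$, by induction on its skeleta, and mark one point over each vertex. The marked points will be interior to free simplices, and no two of them will be adjacent. Over an original vertex of $J$ we mark any free lift. Suppose the boundary of a $k$-simplex $\sigma$ has been treated, and number the free lifts of $\sigma$ by $0,\dots,q$, where $q\ge k$. The marked point over a vertex $v\in\partial\sigma$ is unbranched. It therefore lies in exactly one lift of $\sigma$, and that lift is free. Color $v$ by its number. This coloring is proper, because marked points are not adjacent. Extend it by Lemma \ref{lem:color}, and mark the point over each new vertex in the lift named by its color. Properness means that the marked points are still not adjacent.

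Extend the subdivision of $J$ to $N$ by taking joins with the simplices of $Z$, and mark also the vertices of $O$. By the definition of a free simplex, no marked vertex over $J$ is adjacent to $O$. This is the required marking.

\smallskip
\emph{Step 3: proof of} (b). We modify the marking until $\Gamma$ collapses to $O$. The only move is the following. Take a simplex $\tau\not\subset\partial X$ of dimension $n$ or $n-1$, star $f(\tau)$ and all its lifts at their barycenters, and mark the barycenter $w$ of $\tau$. The point $w$ is unbranched, so this gives a new marking. Outside $O$ the complex $\Gamma$ will always be a graph. Since $\dim\tau\ge2$, the move subdivides no simplex of $\Gamma$. It only joins $w$ to the marked vertices in the star of $\tau$.

Let $K$ be the triangulation of $X$ from Step 2. If an $n$-simplex of $K$ contains no marked vertex, we apply the move to an $n$-simplex inside it, which adds an isolated vertex to $\Gamma$. So we may assume that every $n$-simplex of $K$ contains a marked vertex.

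Suppose that $\Gamma$ is disconnected. Since $X$ is connected, there are two $n$-simplices of $K$, with a common $(n-1)$-face, whose union $V$ contains marked vertices from different components of $\Gamma$. Note that $f|V$ is injective. In the current triangulation of $V$, choose a shortest chain $\sigma_0,\dots,\sigma_\ell$ of $n$-simplices such that consecutive ones share an $(n-1)$-face, and $\sigma_0$ and $\sigma_\ell$ contain marked vertices from different components. Since $\Gamma$ is full, $\ell\ge1$. The intermediate simplices and the face $\tau=\sigma_0\cap\sigma_1$ contain no marked vertices. Apply the move to $\tau$.

If $\ell=1$, then $w$ is joined to exactly two marked vertices, and these lie in different components. If $\ell\ge2$, then $w$ is joined only to the marked vertex of $\sigma_0$. In this case $\sigma_2,\dots,\sigma_\ell$ are not subdivided, because $f|V$ is injective. Thus
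\[
w*(\sigma_1\cap\sigma_2),\ \sigma_2,\ \dots,\ \sigma_\ell
\]
is a shorter chain of the same kind. After finitely many moves the number of components therefore drops by one.

Throughout, one component of $\Gamma$ collapses to $O$ and the others are trees. In the end $\Gamma$ collapses to $O$, and $A$ is a regular neighborhood of $O$.
\end{proof}

\section{Generic branched covering maps}
\label{sec:generic}

In this section we show that every branched cover can be made generic. We begin with the local statement.

\begin{lemma}\label{lem:fill}
Let $j\ge2$, and let $\phi\colon S\to\partial\bB^j$ be a generic branched cover, where $S$ is the boundary of a disjoint union of $j$-balls. Then $\phi$ extends to a generic branched cover of these balls onto $\bB^j$. On a component of degree one, any homeomorphic extension may be prescribed.
\end{lemma}

\begin{proof}
Suppose first that $S$ is connected, and let $e=\deg\phi$.

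Let $j\in\{2,3\}$. Take $e$ copies of $\bB^j$ and $e-1$ disjoint standard half-disks of dimension $j-1$, each meeting $\partial\bB^j$ in a $(j-2)$-disk. Cut the $i$th and $(i+1)$st copies along the $i$th half-disk, and glue them crosswise. The result is a boundary connected sum of balls. It is therefore a ball, and it covers $\bB^j$ generically, with $a=2$ along $e-1$ disjoint $(j-2)$-disks.

The boundary map of this model differs from $\phi$ by orientation-preserving homeomorphisms of the source and the target. For $j=2$ this is clear. For $j=3$, genericity says that each singular fiber of $\phi$ has $e-1$ points, and the assertion is the classical theorem of L\"uroth and Clebsch that such covers $\bS^2\to\bS^2$ are determined up to equivalence by their degree; see \cite[Section 4]{BE2}. Coning the two homeomorphisms gives the required extension.

Now let $j\ge4$. We use induction on $e$. Triangulate $\phi$ and regard both balls as cones, with points $tz$, $0\le t\le1$. If $e\le j$, the cone of $\phi$ is generic. So let $e>j$. Apply Proposition \ref{prop:domain}(b) to $\phi$ in dimension $j-1$, with $O$ an unbranched point. We obtain a fundamental domain $A_0\subset S$ which is a ball and satisfies \eqref{eq:good}.

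Let $X$ be the disjoint union of the cone $C(S)$ and a copy of $\bB^j$. Let $f\colon X\to\bB^j$ be the cone of $\phi$ on the first component and the identity on the second. Then
\[
A=\{tz:z\in A_0,\ t\le\tfrac12\}\ \sqcup\ \{ty:y\in\partial\bB^j,\ t\ge\tfrac12\}
\]
is a fundamental domain for $f$. It consists of a ball in the interior of $C(S)$ and a boundary collar in the second component. The manifold $P$ in the definition of $X_A$ is thus an annulus. Hence $X_A$ arises from $C(S)$ by replacing an interior ball with the union of an annulus and a ball. So $X_A$ is a ball, and $f_A$ extends $\phi$.

For $y\in\partial\bB^j$, put $b(y)=a_\phi(y)+\mu_{A_0}(y)-1$. By \eqref{eq:a},
\[
a_{f_A}(ty)\le b(y)\quad\text{for }t\ne0,\tfrac12,\qquad a_{f_A}(\tfrac12y)\le b(y)+1.
\]
Since $\dim\{b\ge i\}\le j-1-i$ for all $i\ge0$, the cover $f_A$ satisfies the genericity condition away from the center $0$.

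By Lemma \ref{lem:removal}, the fiber over $0$ consists of the unbranched center of the second component and one other point $x$. This point has index $e-1$. Triangulate $f_A$ so that $0$ is a vertex whose star lies in $\interior\bB^j$. The map $\lk x\to\lk0$ is a generic cover of degree $e-1$ between spheres. By the induction hypothesis, we may replace $f_A$ on the star of $x$ by a generic extension of this map. The resulting cover is generic.

If $S$ is disconnected, we extend over each component separately and put the extensions in general position one at a time. Indeed, let $\Phi$ and $\Phi'$ be generic covers of $\bB^j$. Identify $\bB^j$ with a simplex, and triangulate $\Phi'$ so that $\partial\bB^j$ is full. Moving the interior vertices slightly into general position defines a homeomorphism $h$ of $\bB^j$, fixed on the boundary, for which
\[
\dim\bigl(\{a_\Phi\ge i\}\cap h\{a_{\Phi'}\ge i'\}\cap\interior\bB^j\bigr)\le j-i-i'
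\]
for all $i,i'\ge0$. Since $a$ is additive, $\Phi\sqcup(h\circ\Phi')$ is generic. Components of degree one do not contribute to $a$ and need not be moved.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $f\colon X\to N$ be a branched cover and $\Omega$ an open neighborhood of $B_f$. Then $f$ is homotopic, relative to $\partial X\cup(X\setminus\Omega)$, to a generic branched cover whose branch set lies in $\Omega$.
\end{proposition}

\begin{proof}
The genericity condition for the sets $\{a_f\ge1\}$ and $\{a_f\ge2\}$ is automatic. Let $2\le j\le n$, and suppose that it holds for $\{a_f\ge i\}$ whenever $i\le j$. We arrange it for $i=j+1$.

Triangulate $f$ so finely that the star of every simplex of $B_f$ lies in $\Omega$. Let $\mathcal S$ be the set of $(n-j)$-simplices, not contained in $\partial N$, on whose interior $a_f>j$. Star all simplices of dimension greater than $n-j$, in order of decreasing dimension. After this the members of $\mathcal S$ have disjoint open stars.

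Let $\sigma\in\mathcal S$. Its star is the join $\partial\sigma*D$, where the $j$-ball $D$ is the cone on $\lk\sigma$ from the barycenter of $\sigma$. Likewise each lift $\tilde\sigma$ has star $\partial\tilde\sigma*\tilde D$. The restriction of $f$ to the disjoint union of the links of the lifts is a branched cover of $\partial D$. It is generic, because $a_f\le i$ on the interior of each coface of $\sigma$ of codimension $i<j$.

Let $\Phi\colon\bigsqcup\tilde D\to D$ be an extension given by Lemma \ref{lem:fill}, equal to $f$ on the components of degree one. Replace $f$ on the star of each $\tilde\sigma$ by the join of $f|\partial\tilde\sigma$ and $\Phi$. The new map agrees with $f$ on the boundary of this star and maps the star into the same ball. So it is homotopic to $f$ in the required way, and its branch set lies in $\Omega$.

Over the open star of $\sigma$, the new map is topologically the product of $\Phi$ and the identity of an open $(n-j)$-simplex, so it is generic there. Outside the open stars $a_f$ has not changed in $\interior N$, and there the set $\{a_f>j\}$ has dimension less than $n-j$. This completes the induction step.
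\end{proof}

\section{Extension of branched covering maps}
\label{sec:extension}

A \emph{cover with $r$ spare sheets} is a generic branched cover $f\colon X\to N$ together with balls $U_1,\dots,U_r\subset\interior N$ and pairwise disjoint compact sets $O_i\subset X\setminus B_f$ which $f$ maps homeomorphically onto $N\setminus\interior U_i$. Its \emph{reduction} is the map $\bar f\colon\bar X\to N$ obtained by replacing each $O_i$ with a copy of $U_i$, glued along $f$ and mapped to $N$ by inclusion.

The next lemma combines Alexander's construction \cite{Al} with Proposition \ref{prop:generic}.

\begin{lemma}\label{lem:flip}
Let $g\colon(M,\partial M)\to(N,\partial N)$ be a continuous map of degree $d\ge1$ between connected $n$-manifolds which is a branched cover on the boundary. Then, for some $r\ge0$, there is a cover $f\colon X\to N$ of degree $d+r$ with $r$ spare sheets such that $\bar X$ may be identified with $M$, and $\bar f$ is homotopic to $g$ relative to $\partial M$.
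\end{lemma}

\begin{proof}
After a homotopy, $g$ is the product of $g|\partial M$ and the identity on a collar, and $g^{-1}(\partial N)=\partial M$. By general position relative to the collar, we may also assume that $g$ is simplicial and injective on each simplex. Let $\tau_1,\dots,\tau_r$ be the $n$-simplices on which $g$ reverses orientation. Their images lie in $\interior N$.

Replace each $\tau_i$ by a copy of $N\setminus\interior g(\tau_i)$, glued along $g$ and mapped by inclusion. This gives a branched cover $f\colon X\to N$ of degree $d+r$. Let $U_i$ be a regular neighborhood of $g(\tau_i)$, and let $O_i$ be the part of the $i$th copy over $N\setminus\interior U_i$. In the reduction, $\tau_i$ has been replaced by another ball which is also mapped into $U_i$. Hence $\bar X\cong M$ and $\bar f\simeq g$. Finally, apply Proposition \ref{prop:generic} with $\Omega=X\setminus\bigcup O_i$.
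\end{proof}

\begin{theorem}\label{thm:ball}
Let $W$ be a connected $n$-manifold, $n\ge3$. Every branched cover $\phi\colon\partial W\to\partial\bB^n$ of degree $d\ge n$ extends to a branched cover $W\to\bB^n$.
\end{theorem}

\begin{proof}
Extend $\phi$ continuously and apply Lemma \ref{lem:flip}. Here the sets $O_i$ are annuli. We obtain a generic cover $f\colon X\to\bB^n$ of degree $d+r$ which extends $\phi$, where $X$ is $W$ with the interiors of $r$ disjoint balls removed. The $r$ new boundary spheres miss $B_f$ and are mapped homeomorphically onto $\partial\bB^n$.

Suppose $r\ge1$, and let $O$ be one of these spheres. Since $d+r\ge n+1$, Proposition \ref{prop:domain}(b) applies with $R=B_f$. It gives a fundamental domain $A$ which is a collar of $O$, and for which $f_A$ is generic. The manifold $P$ is the complement of a collar in $\bB^n$, hence a ball. So $X_A$ is $X$ with the hole bounded by $O$ filled in, and $f_A=f$ near the other boundary components. After $r$ such steps we have the required cover of $W$.
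\end{proof}

\begin{remark}\label{rem:closed}
Let $V$ be a closed connected $n$-manifold, where $d\ge n\ge3$. Remove a ball from $V$, apply Theorem \ref{thm:ball} to the $d$-fold winding map of the boundary sphere, and cone off. This gives a branched cover $V\to\bS^n$ of degree $d$.
\end{remark}

\section{Deformation of maps to branched covers}
\label{sec:deformation}

We prove Theorem \ref{thm:main} in two stages. First we remove the spare sheets, at the cost of attaching $1$-handles to $M$. Then we cancel these handles over a single ball, using Theorem \ref{thm:ball}.

The following observation keeps track of the homotopy class. Suppose that $M'$ is obtained from $M$ by surgeries inside a submanifold $E\subset\interior M$, which turn $E$ into $E'$. Suppose that $g\colon M\to N$ and $g'\colon M'\to N$ agree on $\overline{M\setminus E}$, and that $g(E)\cup g'(E')$ is contained in a ball. Then $g$ and $g'$ extend to a map of the trace of the surgeries. Indeed, we use the constant homotopy on $\overline{M\setminus E}$ and extend over the rest of the trace with values in the ball. All maps of traces below are constant homotopies along $\partial M\times[0,1]$.

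\begin{lemma}\label{lem:stable}
Let $f\colon X\to N$ be a cover of degree $d+r$ with $r\ge1$ spare sheets, where $d\ge n\ge3$. Then there is a cover $f'\colon X'\to N$ of degree $d+r-1$ with $r-1$ spare sheets such that $\bar X'$ is obtained from $\bar X$ by surgeries on $0$-spheres, and the two reductions extend to a map of the trace.
\end{lemma}

\begin{proof}
Let $O=O_r$ and $R=B_f\cup O_1\cup\dots\cup O_{r-1}$. Every $y\in N$ has at least
\[
(d+r)-a_f(y)-(r-1)\ge n+1-a_f(y)
\]
preimages outside $R$. Proposition \ref{prop:domain}(a) gives a fundamental domain $A\subset X\setminus R$ which is the disjoint union of a regular neighborhood of $O_r$ and some number $k$ of balls. By property (ii), $f(A\setminus O_r)\subset\interior U_r$. Choose the bicollar of the frontier so thin that it misses $O_r\cup R$ and is mapped into $\interior U_r$. Then $f'=f_A$ is a generic cover of degree $d+r-1$, with the spare sheets $O_1,\dots,O_{r-1}$.

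Replacing $O_r$ by $U_r$ turns $A_+$ into a union $E\subset\bar X$ of $k+1$ disjoint balls. The manifold $\bar X'$ arises by replacing $E$ with $P$, and $P$ is a ball with $k$ holes. Filling one component of $E$ with this ball, we see that the replacement amounts to $k$ surgeries on $0$-spheres in $E$. The reductions map $E$ and $P$ into $U_r$, so they extend over the trace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:flip}, and then Lemma \ref{lem:stable} until no spare sheets are left. We obtain a branched cover $f\colon M'\to N$ of degree $d$, a cobordism $T$ from $M$ to $M'$ built from $M\times[0,1]$ by attaching $1$-handles, and a map $T\to N$ which extends $g$ and $f$. We may assume that the handles are attached disjointly. Let $\Sigma_1,\dots,\Sigma_q\subset M'$ be their belt spheres.

The set $M'\setminus\bigcup\Sigma_i$ is homeomorphic to the complement of finitely many balls in $M$. It is connected, and its fundamental group maps onto $\pi_1(N)$ because $g$ is $\pi_1$-surjective. We may therefore choose disjoint circles $\gamma_1,\dots,\gamma_q\subset\interior M'$ such that $\gamma_i$ crosses $\Sigma_i$ transversally once, misses the other belt spheres, and has null-homotopic image in $N$.

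Let $x_1,\dots,x_d$ be the fiber of a regular value in $\interior N$. Again by $\pi_1$-surjectivity, we can join $x_1$ to each other $x_i$ by an arc whose image is a null-homotopic loop. Join $x_1$ also to each $\gamma_i$ by an arc, and let $\Gamma$ be the union of all these arcs and circles. By general position, we may assume that $\Gamma$ misses $B_f$, that the curves meet only at the prescribed end points, and that $f|\Gamma$ identifies only the points $x_1,\dots,x_d$. Then $f(\Gamma)$ is a graph whose inclusion in $N$ is null-homotopic.

Since $n\ge4$, a null-homotopic graph in $\interior N$ lies in the interior of a ball $U\subset\interior N$. This is the simplest case of the engulfing theorem \cite[Chapter 7]{Ze}; it holds because homotopic embeddings of a graph are ambient isotopic when $n\ge4$. Triangulate $f$ with $U$ as a full subcomplex, and replace $U$ by its neighborhood in the barycentric subdivision. Then $W=f^{-1}(U)$ is a manifold, and $f|\partial W\colon\partial W\to\partial U$ is a branched cover of degree $d$. Every component of $W$ maps onto $U$ and so contains one of the points $x_i$. Since $\Gamma\subset W$, it follows that $W$ is connected.

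Perform surgery on $\gamma_1,\dots,\gamma_q$ inside $W$, with any framings. This turns $W$ into a connected manifold $W''$ with the same boundary, and $M'$ into a manifold $M''$. By Theorem \ref{thm:ball}, $f|\partial W$ extends to a branched cover $W''\to U$. Together with $f$ outside $W$, this defines a branched cover $f''\colon M''\to N$. The maps $f$ and $f''$ extend over the trace $T'$ of the surgeries, since the change takes place over $U$.

Each $2$-handle of $T'$ cancels the corresponding $1$-handle of $T$ \cite[Lemma 6.4]{RS}. Hence $T\cup T'$ is homeomorphic to $M\times[0,1]$, relative to $M\times\{0\}$ and $\partial M\times[0,1]$. Under this homeomorphism, the map $T\cup T'\to N$ becomes a homotopy, relative to $\partial M$, from $g$ to a branched cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
The manifold $W'$ is $(n-2)$-connected. The only obstruction to a continuous extension $W\to W'$ therefore lies in
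\[
H^n(W,\partial W;\pi_{n-1}(W'))\cong H_{n-1}(W'),
\]
and it equals $\phi_*[\partial W]=d\,[\partial W']=0$. Apply Theorem \ref{thm:main} to such an extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conc}]
Each homotopy class contains a branched cover by Theorem \ref{thm:main}, or by Edmonds's theorem if $n=3$. Concordant covers are homotopic. Conversely, if $f_t$ is a homotopy between two covers, apply Theorem \ref{thm:main} in dimension $n+1$ to the map $(x,t)\mapsto(f_t(x),t)$.
\end{proof}

The proof of sharpness is the transfer argument of \cite{BE1}, in the form given by Gugnin \cite{Gu}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $M$ be the connected sum of the torus $\bT^n$ and $d$ copies of $N$. Let $g\colon M\to N$ collapse the torus summand and map each copy of $N$ with degree one in the obvious way. Suppose that $g$ is homotopic to a branched cover $f$.

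Triangulate $f$ and compute real cohomology with piecewise smooth forms. Summing a form over the $d$ lifts of each $n$-simplex defines a trace $f_!$. The sums agree on common faces, since each lift of a face is counted with its local index. The trace commutes with the exterior derivative, and
\[
\int_N f_!\alpha\wedge\beta=\int_M\alpha\wedge f^*\beta.
\]
Let $\alpha_1,\dots,\alpha_n$ be closed $1$-forms representing the standard classes of the torus summand, and let $\alpha_I$ be the product of those with indices in $I$. If $0<\#I<n$, then $[\alpha_I]$ annihilates all classes of positive degree pulled back from $N$. So $f_!\alpha_I$ is exact by Poincar\'e duality.

Over an $n$-simplex of $N$, let $\alpha_i^1,\dots,\alpha_i^d$ be the forms induced by $\alpha_i$ on the $d$ sheets. The sum of $\alpha_1^{\kappa(1)}\wedge\dots\wedge\alpha_n^{\kappa(n)}$ over all injections $\kappa\colon\{1,\dots,n\}\to\{1,\dots,d\}$ is empty, hence zero. M\"obius inversion over the partitions of $\{1,\dots,n\}$ now expresses $(n-1)!\,f_!(\alpha_1\wedge\dots\wedge\alpha_n)$ as a fixed linear combination of products $f_!\alpha_{I_1}\wedge\dots\wedge f_!\alpha_{I_s}$ with $s\ge2$. These products are exact. This contradicts $\int_M\alpha_1\wedge\dots\wedge\alpha_n=1$.
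\end{proof}

\begin{remark}
By Proposition \ref{prop:generic}, the covers in Theorem \ref{thm:main} may be taken generic. In particular, they may be taken simple: off a set of codimension three in $\interior N$, each fiber has at least $d-1$ points.
\end{remark}

\begin{remark}
Branched covers between closed manifolds are BLD. Hence quasiregular ellipticity and BLD-ellipticity pass from a closed manifold $M$ to $N$ along every $\pi_1$-surjective map of degree at least $n$. For example, Theorem \ref{thm:main} produces branched covers $\bT^4\to\#^3(\bS^2\times\bS^2)$. Their existence was denied in \cite{PS}, but has since been established in \cite{PZ2}.
\end{remark}

\section{Initial packages, Semmes metrics, and BLD-maps}
\label{sec:Semmes}

We follow \cite{Se} and \cite[Section 4]{PRW}, working in the PL category. An \emph{initial package with $m$ pieces} consists of a connected $n$-manifold $H\subset\bS^n$ with connected nonempty boundary, and embeddings $\varphi_1,\dots,\varphi_m\colon H\to\interior H$ with disjoint images. For a word $I=(i_1,\dots,i_k)$, write $|I|=k$ and $\varphi_I=\varphi_{i_1}\circ\dots\circ\varphi_{i_k}$. The space $\bS^n/G$ is obtained by collapsing each component of
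\[
L_\infty=\bigcap_{k\ge0}\bigcup_{|I|=k}\varphi_I(H)
\]
to a point. These points correspond to infinite words, and we denote the set of them by $\mathcal C$.

The manifolds $Y_0=\overline{\bS^n\setminus H}$ and $Y=\overline{H\setminus\bigcup_i\varphi_i(H)}$ are connected. Fix piecewise flat metrics on them, and give $\varphi_I(Y)$ the metric for which $\varphi_I|Y$ is a similarity of ratio $\lambda^{|I|}$. The induced length metric on $\bS^n\setminus L_\infty$ has completion $\bS^n/G$, and in it the image of $\varphi_I(H)$ has diameter at most $C\lambda^{|I|}$. A \emph{Semmes metric} $d_\lambda$ is any metric bilipschitz equivalent to this one.

The existence proof uses the self-similar construction of \cite{HR,PRW}. When $n=3$, we use Theorem \ref{thm:ball} and \cite[Theorem 3.1]{PRW} in place of Theorem \ref{thm:ext}. The latter is the statement of Theorem \ref{thm:ext} for $n=3$, $p\ge2$, and $\phi$ bijective on boundary components.

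\begin{proof}[Proof of Theorem \ref{thm:BLD}]
Suppose there is an $L$-BLD-map of degree $d$. On each simplex of $\bS^n\setminus L_\infty$ it is Lipschitz, and its Jacobian has absolute value at least $L^{-n}$ almost everywhere. By the area formula, $\bS^n\setminus L_\infty$ has finite volume. This volume is
\[
\operatorname{vol}Y_0+\operatorname{vol}Y\sum_{k\ge0}(m\lambda^n)^k,
\]
so $m\lambda^n<1$.

Conversely, suppose that $m\lambda^n<1$, and fix a unit cube $Q\subset\R^n\subset\bS^n$. For large $k$, the interior of $Q$ contains $m^k$ disjoint cubes of side $\lambda^k$. Passing to the package $(\varphi_I)_{|I|=k}$ and the constant $\lambda^k$ changes the metric only by a bilipschitz map. We may thus assume that there are similarities $\psi_1,\dots,\psi_m\colon Q\to\interior Q$ of ratio $\lambda$ with disjoint images. We choose $\psi_i$ to preserve orientation exactly when $\varphi_i$ does.

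Fix a branched cover $\phi\colon\partial H\to\partial Q$ of degree $d$. It exists by Remark \ref{rem:closed} if $n\ge4$, and by the classical theory of surfaces if $n=3$. Theorem \ref{thm:ext} gives branched covers
\[
F_0\colon Y_0\to\overline{\bS^n\setminus Q},\qquad F_1\colon Y\to\overline{Q\setminus\textstyle\bigcup_i\psi_i(Q)}
\]
which equal $\phi$ on $\partial H$, and for which $F_1=\psi_i\circ\phi\circ\varphi_i^{-1}$ on $\varphi_i(\partial H)$. Set $F=F_0$ on $Y_0$ and $F=\psi_I\circ F_1\circ\varphi_I^{-1}$ on $\varphi_I(Y)$. These maps fit together to a discrete open map of degree $d$ on $\bS^n\setminus L_\infty$. By self-similarity, it is $L$-BLD for some $L$. In particular it is Lipschitz, and it extends to a Lipschitz map $F\colon\bS^n/G\to\bS^n$.

The extension maps $\mathcal C$ bijectively onto the limit set of the similarities, and maps the image of each $\varphi_I(H)$ onto $\psi_I(Q)$. Hence $F$ is discrete and open, and has degree $d$.

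It remains to bound from below the length of the image of a path which meets $\mathcal C$. Let $x\in\mathcal C$, and let $I_k$ be the initial segment of length $k$ of its word. For $y\ne x$, let $k$ be the largest integer for which $y$ lies in the image of $\varphi_{I_k}(H)$, with $k=-1$ if there is none. Then $d_\lambda(x,y)\le C\lambda^k$. On the other hand, $F(x)\in\psi_{I_{k+2}}(Q)$ and $F(y)\notin\interior\psi_{I_{k+1}}(Q)$. Therefore
\begin{equation}\label{eq:radial}
d_\lambda(x,y)\le C'\,|F(x)-F(y)|,
\end{equation}
where $C'$ does not depend on $x$ or $y$.

Let $\gamma$ be a path and $s<t$. If $\gamma|[s,t]$ misses $\mathcal C$, then
\[
d_\lambda(\gamma(s),\gamma(t))\le L\,\ell(F\circ\gamma|[s,t]).
\]
If it meets $\mathcal C$ at a point $x$, we apply \eqref{eq:radial} to $\gamma(s)$ and $\gamma(t)$, and obtain the same bound with $C'$ in place of $L$. Summing over partitions gives $\ell(\gamma)\le\max\{L,C'\}\,\ell(F\circ\gamma)$. Thus $F$ is BLD.
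\end{proof}

\begin{remark}
The same gluing applies to open manifolds. A connected oriented PL $n$-manifold with one end, $n\ge4$, is exhausted by compact connected submanifolds with connected boundaries. For $d\ge n$, map these boundaries onto concentric spheres by Remark \ref{rem:closed}, and extend by Theorem \ref{thm:ext}. This gives a proper branched cover of degree $d$ onto $\R^n$. In particular, every contractible open PL $n$-manifold admits such a map.
\end{remark}

\end{document}
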